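\documentclass[runningheads]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Concave connection cost Facility Location and Star Inventory Routing at the approximation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Concave connection costs and \textsc{SIRPFL} at the threshold}
\institute{}
\maketitle

\begin{abstract}
Metric facility location cannot be approximated below $\alpha_*\approx1.463$ unless $\mathrm P=\mathrm{NP}$, and recent algorithms attain this ratio. We show that $\alpha_*$ is also attainable when clients have individual penalties or, more generally, individual concave connection costs. The previous ratio for both problems was $1.488$.

We then consider \emph{star inventory routing with facility location}. For the uncapacitated variant we obtain $\alpha_*$. For the splittable variant we improve $3.236$ to the optimal $\alpha_*+\eps$, by means of an approximation scheme for the problem with a single client. For the unsplittable variant we improve $6.029$ to $2.064$ and prove a lower bound of $1.933\ldots$, which we match up to $\eps$ when no demand exceeds half of the capacity.

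\keywords{Facility location \and Inventory Routing \and Approximation}
\end{abstract}

\section{Introduction}

An instance of the metric uncapacitated facility location problem (\textsc{ufl}) consists of facilities $F$ with opening costs $f_i$, clients $J$, and a metric $d$ on $F\cup J$. A solution is a set $S\subseteq F$, and its cost is $\sum_{i\in S}f_i+\sum_{j\in J}d(j,S)$. In facility location with penalties (\textsc{flp}), client $j$ has a penalty $p_j$ and pays only $\min\{p_j,d(j,S)\}$.

The Star Inventory Routing Problem with Facility Location (\textsc{sirpfl}) of Jiao and Ravi~\cite{JR} adds days $1,\dots,T$. Each client has demands, each with a size and a due day. One trip from an open facility $i$ to client $j$ costs $d(i,j)$. A unit that is due on day $t$ and arrives on day $s\le t$ incurs a holding cost $h^j_{s,t}\ge0$. As in~\cite{JR}, this cost is nonincreasing in $s$. We minimize the sum of opening, trip and holding costs.

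There are three variants. Trips in the \emph{uncapacitated} variant carry any amount, and in the other two they carry at most $U$ units. In the \emph{splittable} variant a demand may be divided among trips. In the \emph{unsplittable} variant it has size at most $U$ and travels on one trip. The case of one client and one open facility is called the Inventory Access Problem (\textsc{iap}).

For $\rho\ge1$, let $\Gamma(\rho)$ denote the solution $\gamma$ of
\[ \gamma=\rho\,(1+2e^{-\gamma}). \]
We write $\alpha_*=\Gamma(1)=1.463\ldots$, and note that $\Gamma(3/2)=1.933\ldots$.

\subsection{Previous work}

No polynomial algorithm for \textsc{ufl} has a constant ratio below $\alpha_*$ unless $\mathrm P=\mathrm{NP}$~\cite{GK,Vygen}. Since \textsc{ufl} is a special case of \textsc{flp} and of all variants of \textsc{sirpfl}, they inherit this bound. For many years the best ratio for \textsc{ufl} was Li's $1.488$~\cite{Li}, which combines the algorithms of~\cite{JMMSV} and~\cite{BA}.

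The gap was closed in 2026. Byrka et al.~\cite{BGH} introduced an iterative randomized rounding for $k$-median, and OpenAI~\cite{OAI} refined it to the ratio $1+2/e+\eps$. As noted in~\cite{BGH2}, this yields $\alpha_*+\eps$ for \textsc{ufl}. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM} simplified the rounding and removed the $\eps$. We are not aware of an extension of these results to penalties.

For \textsc{flp}, Byrka and Lewandowski~\cite{BL} improved the ratio $1.5148$ of~\cite{LDXX} to $1.488$. Jiao and Ravi~\cite{JR} gave ratios $12$, $24$ and $48$ for the three variants of \textsc{sirpfl}, and ratios $3$ and $6$ for splittable and unsplittable \textsc{iap}. Using the latter, \cite{BL} obtained $1.488$, $\Gamma(3)\approx3.236$ and $\Gamma(6)\approx6.029$ for \textsc{sirpfl}.

Splittable \textsc{iap} is a form of capacitated multi-item lot-sizing, for which constant factors are known in related models~\cite{LLS,LiLot}. Unsplittable \textsc{iap} contains bin packing with time windows. There the best ratio was $2$~\cite{Myung}; see also~\cite{CHHY}.

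\subsection{Concave connection costs}

In the problem \textsc{ncc-fl}, introduced in~\cite{BL}, client $j$ pays $g_j(d(j,S))$, where $g_j$ is nonnegative, nondecreasing and concave. It links the problems above in two ways, both observed in~\cite{BL}. Such a function is a nonnegative combination of a constant and functions $\min\{p,\cdot\}$. Also, the optimal cost of an \textsc{iap} instance is a concave function of the cost of a trip.

\begin{table}[h]
\centering
\begin{tabular}{r|c|c|c}
 & \textbf{previous}~\cite{BL} & \textbf{our results} & \textbf{lower bound}\\ \hline
\textsc{flp}, \textsc{ncc-fl} & 1.488 & $\alpha_*$ & $\alpha_*$\\ \hline
uncapacitated \textsc{sirpfl} & 1.488 & $\alpha_*$ & $\alpha_*$\\ \hline
splittable \textsc{sirpfl} & 3.236 & $\alpha_*+\eps$ & $\alpha_*$\\ \hline
unsplittable, demands $\le U/2$ & 6.029 & $\Gamma(3/2)+\eps$ & $\Gamma(3/2)$\\ \hline
unsplittable \textsc{sirpfl} & 6.029 & 2.064 & $\Gamma(3/2)$
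\end{tabular}
\vspace{8pt}
\caption{Approximation ratios. The lower bound $\Gamma(3/2)$ is new.}
\label{tab}
\end{table}

\subsection{Our results}

Table~\ref{tab} lists the ratios. Our algorithms are randomized; ratios and polynomial running times hold in expectation. We prove the following.
\begin{enumerate}
\item For every fixed $\gamma\ge1.46$, \textsc{flp} and \textsc{ncc-fl} have a bifactor $(\gamma,1+2e^{-\gamma})$-approximation, where the first factor applies to opening costs and the second to all other costs. In~\cite{BL} this required $\gamma\ge1.6774$. The choice $\gamma=\alpha_*$ gives the optimal ratio (Sections~\ref{sec:round}--\ref{sec:ncc}).
\item Splittable \textsc{iap} has a $(1+\eps)$-approximation for every fixed $\eps>0$. Unsplittable \textsc{iap} has a $1.645$-approximation, and a $(3/2+\eps)$-approximation if all demands are at most $U/2$. These give the ratios for \textsc{sirpfl} (Section~\ref{sec:irp}).
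\item Unsplittable \textsc{sirpfl} is NP-hard to approximate below $\Gamma(3/2)$, even if all demands are at most $U/2$ (Section~\ref{sec:hard}).
\end{enumerate}
One case remains unsettled. For unsplittable \textsc{sirpfl} with demands above $U/2$, we only locate the threshold between $1.933$ and $2.064$.

The update rule in Section~\ref{sec:round}, the main part of the potential, and the calculation in Lemma~\ref{lem:drift} come from~\cite{OAI,HMM}. So does the idea, due to~\cite{HMM}, of absorbing numerical errors by independent sampling. We let a client start with a partial assignment and a penalty, and we add to the potential a term that measures the spread of its distances. The sampling step pays for this term. The extra room lets us replace the comparison inequality of~\cite{OAI}, which is proved there with polynomial certificates, by the elementary Lemma~\ref{lem:comp}. Our proofs therefore use no result of~\cite{OAI,HMM}.

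\section{Iterative rounding with penalties}\label{sec:round}

We round a rational vector $y\in[0,1]^F$ without looking at the clients. We assume that facilities have distinct locations, since only the cheapest one at a location is needed. Fix an integer $n\ge\max\{|F|,100\}$, and write $[x]^+=\max\{x,0\}$.

For $v,w\in[0,1]$ define
\[ A(v)=3-2\int_0^1e^{-vx}dx,\qquad P(v)=\tfrac12A'(v)=\int_0^1xe^{-vx}dx, \]
\[ a(v,w)=A(v)+2P(v)(w-v). \]
The function $A$ is concave and increases from $1$ to $1+2/e$, while $P$ is convex and decreases from $1/2$ to $1-2/e$. Since $a(v,\cdot)$ is a tangent of $A$, we have $1\le a(v,w)\le2$. From $vA(v)=3v-2+2e^{-v}$ we get
\begin{equation}\label{eq:ode}
(1+v)A+vA'=1+3v,\qquad\text{and so}\qquad A+(2+v)A'+vA''=3 .
\end{equation}

Let $\theta=1/(Nn^2)$, where $N\ge40$ is a sufficiently large absolute integer constant. For $k\ge0$ choose $v_k\in[0,1]$ within $\theta^2$ of $(1-\theta)^k$ such that $P(v_k)$ is a rational number of $O(\log(1/\theta))$ bits.

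\begin{algorithm}[h]
\caption{Iterative rounding}\label{alg}
\begin{enumerate}
\item Set $z:=y$ and $S_1:=\emptyset$.
\item For $k=0,1,\dots$, as long as $Y:=\sum_iz_i>1$:
\begin{enumerate}
\item Put $P=P(v_k)$. For every $i$ with $z_i>0$, find $r_i>0$ such that
\[ q_{hi}:=\min\Big\{1,\frac{[1-d(i,h)/r_i]^+}{P}\Big\}\quad\text{satisfies}\quad\sum_hz_hq_{hi}=1 . \]
\item Draw at most one facility, $h$ with probability $\theta z_h$.
\item If $h$ is drawn, add it to $S_1$. Replace each positive $z_i$ by $(1-q_{hi})z_i$, rounded up to a multiple of $\theta y_i$.
\end{enumerate}
\item Add at most one more facility to $S_1$, $i$ with probability $z_i$.
\end{enumerate}
\end{algorithm}

The radius $r_i$ exists because the sum is continuous in $r_i$, equals $z_i\le1$ for small $r_i$, and equals $Y$ for large $r_i$. It is easy to compute, as the sum is piecewise linear in $1/r_i$. The definition gives $q_{ii}=1$ and
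\begin{equation}\label{eq:taper}
\begin{aligned}
q_{hi}>0&\ \Rightarrow\ d(i,h)\le r_i(1-Pq_{hi}),\\
q_{hi}<1&\ \Rightarrow\ d(i,h)\ge r_i(1-Pq_{hi}).
\end{aligned}
\end{equation}
A drawn facility gets $z_h=0$. Hence there are at most $n$ draws, and at most $n/\theta$ iterations in expectation.

\subsection{Analysis: potential function}

\begin{theorem}\label{thm:round}
Let $\eps_n=1/(40n)$. The output of Algorithm~\ref{alg} has the following properties.
\begin{enumerate}
\item[(i)] $\Pr[i\in S_1]\le(1+\eps_n)y_i$ for every $i\in F$.
\item[(ii)] $\Pr[S_1\cap B=\emptyset]\le1/(1+\sum_{i\in B}y_i)$ for every $B\subseteq F$.
\item[(iii)] Let $j$ be a client with distances $d_i=d(i,j)$, let $p\ge0$, and let $0\le x\le y$ with $\sum_ix_i\le1$. Then $\E\min\{p,d(j,S_1)\}$ is at most
\[ \Big(1+\frac2e+\eps_n\Big)\sum_ix_id_i+\Big(1-\sum_ix_i\Big)p+\frac13\sum_{i,t}x_ix_t[d_i-d_t]^+ . \]
\end{enumerate}
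\end{theorem}

The main ingredient is the following inequality, whose proof we defer to Section~\ref{sec:comp}.

\begin{lemma}\label{lem:comp}
Let $v,w\in[0,1]$ and $P=P(v)$. Let $i,t$ be independent random indices with the same finite distribution. Suppose that $D_i,R_i\ge0$ and $s_i,q_{ti}\in[0,1]$ satisfy $\E_iD_i=1$ and
\begin{equation}\label{eq:adm}
R_i(1-Pq_{ti})\le D_i+D_t\qquad\text{whenever }q_{ti}<1 .
\end{equation}
Put $\rho_i=\E_tq_{ti}$, $K_i=D_i+1$, $\chi_i=1-Ps_i$, and
\begin{align*}
M_i&=(a(v,0)-1)D_i+(2-s_i)PwK_i,\\
Z_i&=\chi_i\big((1-\rho_i)R_i-K_i\big)+\rho_iM_i-\E_t(1-q_{ti})[D_t-2D_i]^+ .
\end{align*}
Then $\E_iZ_i\le2P(w-v)^2+\frac13\E_i[1-D_i]^+$.
\end{lemma}

Fix $j,p,x$ as in (iii). For the analysis we maintain a vector $0\le u\le z$, initially $u=x$, and the quantities
\[ w=\sum_iu_i,\qquad V=\sum_iu_id_i,\qquad Q=\sum_{i,t}u_iu_t[d_i-d_t]^+,\qquad b=\min\{p,d(j,S_1)\}. \]
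When $h$ is drawn, every $u_i$ is multiplied by $1-q_{hi}$. In addition, with probability $u_h/z_h$ we call the draw \emph{inner}, and then we also set $u_i:=0$ for all $i$ with $2d_i\ge d_h$. The other draws are \emph{outer}. The potential is
\[ \phi_v=\Psi_v+Q/3,\qquad\text{where }\Psi_v=a(v,w)V+(1-w)b . \]

\begin{lemma}\label{lem:drift}
In an iteration with parameter $v=v_k$, the expected change of $\phi_v$ is at most $\theta\,vA''(v)(w-v)V$.
\end{lemma}

\begin{proof}
We divide all expected changes by $\theta$. An inner draw of $h$ then has weight $u_h$, and an outer draw has weight $o_h=z_h-u_h$. If $w=0$, then $\phi_v=b$ cannot increase, so let $w>0$. Write $a=a(v,w)$.

A draw of $h$ multiplies $u_iu_t$ by at most $1-q_{hi}$, and $\sum_hz_hq_{hi}=1$. So the change of $Q$ is at most $-Q$.

After an inner draw of $t$ we have $b\le d_t$. As the coefficient of $V$ is at most $2$, the new value of $\Psi_v$ is at most $d_t-\sum_iu_i(1-q_{ti})[d_t-2d_i]^+$. Hence inner draws change $\Psi_v$ by at most
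\begin{equation}\label{eq:inner}
V-waV-w(1-w)b-\sum_{i,t}u_iu_t(1-q_{ti})[d_t-2d_i]^+ .
\end{equation}

An outer draw of $h$ decreases $w$ by $\Delta_h=\sum_iu_iq_{hi}$ and $V$ by $W_h=\sum_iu_id_iq_{hi}$. With $b_h=\min\{b,d_h\}$, it changes $\Psi_v$ by at most
\[ \Delta_hb_h-aW_h-2P\Delta_hV+2P\Delta_hW_h . \]
Let $\rho_i=\sum_tu_tq_{ti}/w$, so that $\sum_ho_hq_{hi}=1-w\rho_i$. Choose $s_i\in[0,1]$ with $\sum_ho_hq_{hi}^2=s_i(1-w\rho_i)$, and put $\chi_i=1-Ps_i$. If $q_{hi}>0$, then $b_h\le d_i+r_i(1-Pq_{hi})$ by~\eqref{eq:taper}. Therefore
\begin{align*}
\sum_ho_hq_{hi}b_h&\le(1-w\rho_i)\min\{b,\ d_i+\chi_ir_i\}\\
&\le(1-w)b+w(1-\rho_i)(d_i+\chi_ir_i).
\end{align*}
Moreover, $2q_{hi}q_{ht}\le q_{hi}^2+q_{ht}^2$ gives $2\Delta_hW_h\le\sum_iu_iq_{hi}^2(V+wd_i)$. So outer draws change $\Psi_v$ by at most
\begin{multline}\label{eq:outer}
w(1-w)b+\sum_iu_i\Big\{w(1-\rho_i)(d_i+\chi_ir_i)\\
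-(1-w\rho_i)\big(ad_i+2PV-Ps_i(V+wd_i)\big)\Big\}.
\end{multline}

The terms with $b$ in~\eqref{eq:inner} and~\eqref{eq:outer} cancel. If $V=0$, then $u$ is supported on a single facility $i$, with $d_i=0$ and $\rho_i=1$, and all other terms vanish.

If $V>0$, give index $i$ probability $u_i/w$, and put $D_i=wd_i/V$ and $R_i=wr_i/V$. Condition~\eqref{eq:adm} follows from~\eqref{eq:taper} and the triangle inequality. Using $\E_iPs_iK_i=2-\E_i\chi_iK_i$, the sum of~\eqref{eq:inner} and~\eqref{eq:outer} equals
\[ V\big(1+3w-(1+w)a-2Pw\big)+wV\,\E_iZ_i . \]
By~\eqref{eq:ode}, the bracket equals $vA''(v)(w-v)-2P(w-v)^2$. By Jensen's inequality,
\[ Q=wV\,\E_{i,t}[D_i-D_t]^+\ge wV\,\E_t[1-D_t]^+ . \]
Adding $-Q/3$ and applying Lemma~\ref{lem:comp} with $w\le1$ completes the proof.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:round}]
(i) In one iteration, $i$ is opened with probability $\theta z_i$. Before rounding, $z_i$ decreases by $\theta z_i\sum_hz_hq_{hi}=\theta z_i$ in expectation. Rounding adds at most $n\theta y_i\le\eps_ny_i$ in total, and Step~3 opens $i$ with probability $z_i$.

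(ii) Let $\zeta=\sum_{i\in B}z_i$. Let $\psi=1/(1+\zeta)$ while $S_1\cap B=\emptyset$, and $\psi=0$ afterwards. Suppose $\psi>0$. Draws from $B$ contribute $-\theta\zeta/(1+\zeta)$ to its expected change. Any other draw $h$ decreases $\zeta$ by at most $\zeta_h=\sum_{i\in B}z_iq_{hi}\le\zeta$, and so increases $\psi$ by at most $\zeta_h/(1+\zeta)$. Since $\sum_hz_h\zeta_h=\zeta$, the process $\psi$ is a supermartingale. Step~3 misses $B$ with probability $1-\zeta\le1/(1+\zeta)$.

(iii) Let $V_0=\sum_ix_id_i$; we always have $V\le V_0$. Since $\partial a/\partial v=A''(v)(w-v)$ and $v_{k+1}-v_k=-\theta v_k+O(\theta^2)$, replacing $v_k$ by $v_{k+1}$ changes the potential by
\[ -\theta\,v_kA''(v_k)(w-v_k)V+O(\theta^2)V_0 . \]
This cancels the bound of Lemma~\ref{lem:drift}, except that $w$ and $V$ may have changed in the iteration. That happens with probability at most $\theta Y$ and causes an error $O(\theta)V_0$. So the expected increase in an iteration is $O(\theta^2Y)V_0$.

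The sum of $\theta Y$ over all iterations has expectation at most $n$, the maximal number of draws. The total expected increase is therefore $O(\theta n)V_0$. Initially $b=p$ and $a(v_0,w)\le1+2/e+O(\theta^2)$. For large $N$ the two errors add up to at most $\eps_nV_0$. Finally, because $u\le z$, the expected value of $b$ after Step~3 is at most $V+(1-w)b$, which is at most the potential.
\qed\end{proof}

\subsection{Proving the comparison inequality}\label{sec:comp}

\begin{proof}[of Lemma~\ref{lem:comp}]
Each $Z_i$ is nondecreasing in $w$, so the case $w<v$ follows from the case $w=v$. Assume $w\ge v$ and put
\[ \delta=w-v,\qquad\kappa=a(v,w)-1,\qquad\xi=\tfrac12P\delta^2,\qquad\ell=2Pw-\tfrac38P(1-\delta)-\tfrac{11}8\xi . \]

\smallskip\noindent\textbf{Step 1 --- scalar estimates.}
We first show that
\begin{equation}\label{eq:kappa}
2Pw\le\kappa\le\min\{w,\ 1-P+P\delta\}.
\end{equation}
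The lower bound says $a(v,0)\ge1$, and $\kappa\le w$ follows from $A(0)=1$ and $A'\le1$. The function $A(v)+(2-v)P(v)$ has second derivative $(2-v)P''\ge0$ and equals $2$ at both ends of $[0,1]$, so it is at most $2$. Hence $\kappa\le1-(2-v)P+2P\delta$, and $\delta\le1-v$ gives the last bound.

Next we show that
\begin{equation}\label{eq:ell}
\ell-2\xi\le\tfrac7{12}\qquad\text{and}\qquad\ell-3\xi+P\big(w+\tfrac{27}{20}\big)\le\tfrac43 .
\end{equation}
Taylor expansion gives $P\le\frac12-\frac v3+\frac{v^2}8-\frac{v^3}{30}+\frac{v^4}{144}$. The product of this polynomial with $6+4v+v^2$ is $3-\frac{v^2}{12}-\frac{v^3}{30}+\frac{v^4}{30}-\frac{v^5}{180}+\frac{v^6}{144}\le3$. So $P\le3/(6+4v+v^2)$. Both left sides in~\eqref{eq:ell} are $P$ times a polynomial in $v$ and $\delta$. Substituting the bound on $P$, it suffices to check
\[ \tfrac{11}3v-\tfrac7{12}v^2+\tfrac{57}8\delta-\tfrac{81}{16}\delta^2\le\tfrac{37}8,\qquad
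\tfrac{11}3v-\tfrac43v^2+\tfrac{81}8\delta-\tfrac{105}{16}\delta^2\le\tfrac{203}{40}. \]
These expressions increase with $v\in[0,1]$. At $v=1-\delta$ they become
\[ \tfrac{37}{12}+\tfrac{37}8\delta-\tfrac{271}{48}\delta^2<4.04,\qquad\tfrac73+\tfrac{73}8\delta-\tfrac{379}{48}\delta^2<4.98, \]
which proves~\eqref{eq:ell}.

\smallskip\noindent\textbf{Step 2 --- two bounds for one index.}
Fix $i$ and omit it from the notation. Let $x_t=D+D_t$, so that $\E_tx_t=K$, and let $\bar M=\kappa D+2Pw$. By~\eqref{eq:kappa}, $\bar M\le\kappa K\le wK$. Hence $M=\bar M-sPwK\le\chi\bar M$.

The first bound is
\begin{equation}\label{eq:A}
Z\le\xi K+\E_t[\bar M-x_t-\xi K]^+ .
\end{equation}
We have $Z\le\chi X$ for $X=(1-\rho)R+\rho\bar M-K$, so it suffices to bound $X$. If $R\le K$, then $X\le0$. Otherwise let $\lambda=\min\{1,(R-\bar M)/(PR)\}\in(0,1]$ and write
\[ X=\E_t\big[(1-q_t)R+q_t\bar M-\lambda x_t-(1-\lambda)K\big]. \]
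If $q_t=1$, the expression in brackets is at most $\lambda(\bar M-x_t)\le[\bar M-x_t]^+$. If $q_t<1$, then by~\eqref{eq:adm} and the choice of $\lambda$ it is at most $(1-\lambda)(R-K)$. By~\eqref{eq:kappa},
\[ (1-\lambda)(R-K)\le\frac{[P\delta K-(1-P)(R-K)]^+(R-K)}{PK}\le\frac{P\delta^2K}{4(1-P)}\le\xi K . \]
In both cases the expression is at most $\max\{\xi K,\bar M-x_t\}$, and~\eqref{eq:A} follows.

The second bound is
\begin{equation}\label{eq:B}
Z\le\max\{3\chi D,\ M\}-\chi(1-c)K,\qquad\text{where }c=\tfrac7{20}P\le\tfrac7{40}.
\end{equation}
For $q\in[0,1]$ we have $q(1-q)\le\frac7{20}(1-\frac q2)$, and hence $Pq(1-q)/(1-Pq)\le c$. Together with~\eqref{eq:adm}, this gives
\[ (1-q_t)\big(R-[D_t-2D]^+\big)\le3(1-q_t)D+cx_t . \]
Multiplying the last term of $Z$ by $\chi$ can only increase $Z$. Thus $Z\le3\chi(1-\rho)D+\rho M+\chi cK-\chi K$, which implies~\eqref{eq:B}.

\smallskip\noindent\textbf{Step 3 --- averaging.}
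Define $g(D)=\xi(D+3)+\frac13[1-D]^+-[\ell-D]^+$. We claim that
\begin{equation}\label{eq:row}
Z\le g(D)+\E_t[\ell-D_t]^+ .
\end{equation}
This proves the lemma. On averaging over $i$, the terms with $\ell$ cancel, and $4\xi+\frac13\E_i[1-D_i]^+$ remains.

Let $D\ge3/8$. Since $1-\kappa\ge P(1-\delta)$, we have $\bar M-D-\xi K\le\ell$. So~\eqref{eq:A} gives $Z\le\xi K+\E_t[\ell-D_t]^+$. The first inequality in~\eqref{eq:ell} gives $[\ell-D]^+\le2\xi+\frac13[1-D]^+$, that is, $g(D)\ge\xi K$. This proves~\eqref{eq:row}.

Let $D\le3/8$. We show that the right side of~\eqref{eq:B} is at most $g(D)$. For fixed $s$ it is convex in $D$, and $g$ is concave on $[0,3/8]$, so we check the two endpoints.
\begin{itemize}
\item At $D=0$ it is at most $(2-s)Pw-1+Ps+c\le P(w+\frac{27}{20})-1$. This is at most $g(0)=3\xi+\frac13-[\ell]^+$: use~\eqref{eq:ell} if $\ell\ge0$, and $P\le\frac12$ if $\ell<0$.
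\item At $D=3/8$ we have $3D\le(1-c)K$. Also, by~\eqref{eq:kappa},
\[ M-\chi(1-c)K\le\chi(\kappa-1+c)K\le\chi P\big(\delta-\tfrac{13}{20}\big)K\le\xi K\le g(3/8). \]
\end{itemize}
Thus~\eqref{eq:row} holds for all $D$.
\qed\end{proof}

\section{Combining two roundings for FLP}\label{sec:flp}

We now open additional facilities independently. This lowers the connection factor and pays for the last term in Theorem~\ref{thm:round}(iii).

\begin{theorem}\label{thm:flp}
Fix a computable constant $\gamma\ge1.46$. Given $y\in[0,1]^F$, we can sample in expected polynomial time a set $S$ with $\Pr[i\in S]\le\gamma y_i$ for all $i$, such that
\[ \E\min\{p,d(j,S)\}\le(1+2e^{-\gamma})\sum_ix_i\,d(i,j)+\Big(1-\sum_ix_i\Big)p \]
for every client $j$, every $p\ge0$, and every $0\le x\le y$ with $\sum_ix_i\le1$.
\end{theorem}

\begin{proof}
Take $n\ge\gamma$ and a rational $\tau\in[\gamma-1-2\eps_n,\ \gamma-1-\eps_n]$, so that $\tau\ge0.45$. Let $S_2$ contain each $i$ independently with probability $\min\{1,\tau y_i\}$, and return $S=S_1\cup S_2$. The bound on $\Pr[i\in S]$ follows from Theorem~\ref{thm:round}(i).

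We may assume that $x_i=0$ whenever $d_i>p$, since this only decreases the claimed bound. Let $C=\sum_ix_id_i$, $\Pi=(1-\sum_ix_i)p$ and $m(r)=\sum_{i:d_i\le r}x_i$. Then
\[ C+\Pi=\int_0^p(1-m(r))\,dr,\qquad\sum_{i,t}x_ix_t[d_i-d_t]^+\le\int_0^pm(r)(1-m(r))\,dr . \]
Put $\omega(m)=(1-\tau m/n)^n$ and $\omega_1=\omega(1)$. By the AM--GM inequality, $\Pr[d(j,S_2)>r]\le\omega(m(r))$. Write $\omega=\omega_1+(\omega-\omega_1)$, and apply Theorem~\ref{thm:round}(iii) to the first part and (ii) to the second. With $m=m(r)$, we obtain
\begin{align*}
\E\min\{p,d(j,S)\}&\le\int_0^p\Pr[d(j,S_1)>r]\,\omega(m)\,dr\\
&\le\omega_1\Big(\big(1+\tfrac2e+\eps_n\big)C+\Pi\Big)+\int_0^p\Big(\frac{\omega_1}3m(1-m)+\frac{\omega(m)-\omega_1}{1+m}\Big)dr .
\end{align*}

On $[0,1]$ we have $\omega''\ge2k$, where $k=\frac12\tau^2(1-\frac1n)\omega_1$. So $\omega(m)-\omega_1\le(1-m)(1-\omega_1-km)$, and therefore
\[ \frac{\omega(m)-\omega_1}{1+m}\le(1-\omega_1)(1-m)-\frac{1-\omega_1+k}2\,m(1-m). \]
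Furthermore, $(1-\omega_1+k)/\omega_1\ge e^{0.45}-1+0.99\cdot0.45^2/2>2/3$. The last integral is thus at most $(1-\omega_1)(C+\Pi)$, and the total is at most $\big(1+(\frac2e+\eps_n)\omega_1\big)C+\Pi$.

Finally, $\omega_1\le e^{-\tau-\tau^2/(2n)}\le e^{-\tau-4\eps_n}\le e^{1-\gamma-2\eps_n}$, so $(\frac2e+\eps_n)\omega_1\le2e^{-\gamma}$.
\qed\end{proof}

The standard relaxation of \textsc{flp} minimizes
\[ \sum_if_iy_i+\sum_{i,j}d(i,j)x_{ij}+\sum_jp_j\Big(1-\sum_ix_{ij}\Big) \]
subject to $0\le x_{ij}\le y_i\le1$ and $\sum_ix_{ij}\le1$. Rounding its optimum with $\gamma=\alpha_*$ gives the following.

\begin{corollary}
There is an $\alpha_*$-approximation algorithm for \textsc{flp}.
\end{corollary}

\section{Solving NCC-FL with the same rounding}\label{sec:ncc}

Theorem~\ref{thm:flp} holds for all penalties at once, so it also covers concave costs.

\begin{corollary}\label{cor:ncc}
For every computable constant $\gamma\ge1.46$, there is an algorithm for \textsc{ncc-fl} whose expected cost is at most
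\[ \gamma\sum_{i\in S^*}f_i+(1+2e^{-\gamma})\sum_jg_j(d(j,S^*)) \]
for every nonempty $S^*\subseteq F$. In particular, \textsc{ncc-fl} has an $\alpha_*$-approximation.
\end{corollary}

\begin{proof}
Minimize $\gamma\sum_if_iy_i+(1+2e^{-\gamma})\sum_{i,j}g_j(d(i,j))x_{ij}$ subject to $0\le x_{ij}\le y_i\le1$ and $\sum_ix_{ij}=1$, and round $y$ by Theorem~\ref{thm:flp}. (For $\gamma=\alpha_*$ the two weights are equal. In general they may be replaced by slightly smaller rationals, since both inequalities on $\gamma$ in the proof of Theorem~\ref{thm:flp} can be met with slack of order $1/n$.) As $\sum_iy_i\ge1$, the set $S$ is nonempty.

Fix $j$, and let $0=p_0<\dots<p_l$ list $0$ and the distances from $j$ to facilities. Let $\sigma_k$ be the slope of $g_j$ between $p_{k-1}$ and $p_k$, and let $\sigma_{l+1}=0$. At these distances,
\[ g_j(r)=g_j(0)+\sum_{k=1}^l(\sigma_k-\sigma_{k+1})\min\{p_k,r\}, \]
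and all coefficients are nonnegative. Apply Theorem~\ref{thm:flp} with $p=p_k$ to the values $x_{ij}$ with $d(i,j)\le p_k$. It gives
\[ \E\min\{p_k,d(j,S)\}\le(1+2e^{-\gamma})\sum_ix_{ij}\min\{p_k,d(i,j)\}. \]
Summing over $k$ and $j$ bounds the expected cost by the value of the program.
\qed\end{proof}

\section{Approximation algorithms for SIRPFL}\label{sec:irp}

We use the reduction of~\cite{BL}, in a form that allows randomized algorithms for \textsc{iap}.

\begin{lemma}\label{lem:red}
A $\rho$-approximation for a variant of \textsc{iap}, with $\rho$ a rational constant, gives a $\Gamma(\rho)$-approximation for the same variant of \textsc{sirpfl}.
\end{lemma}

\begin{proof}
For each $i$ and $j$, run the algorithm on the demands of $j$ with trip cost $d(i,j)$. Suppose its schedule has $N_{ij}$ trips and holding cost $H_{ij}$. The function $g_j(r)=\min_i(N_{ij}r+H_{ij})$ is concave and nondecreasing, and for each $r$ we know a schedule of cost $g_j(r)$. Apply Corollary~\ref{cor:ncc} with $\gamma=\Gamma(\rho)$.

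An optimal solution, with facilities $S^*$ of cost $F^*$, may be assumed to serve each client from its nearest facility. Hence $\E\sum_jg_j(d(j,S^*))\le\rho(\OPT-F^*)$. Our expected cost is at most $\gamma F^*+(1+2e^{-\gamma})\rho(\OPT-F^*)=\gamma\,\OPT$.
\qed\end{proof}

\begin{theorem}\label{thm:iap}
For every fixed $\eps>0$, splittable \textsc{iap} has a $(1+\eps)$-approximation. Unsplittable \textsc{iap} has a $1.645$-approximation, and a $(3/2+\eps)$-approximation if all demands are at most $U/2$.
\end{theorem}

Uncapacitated \textsc{iap} is solvable exactly by dynamic programming~\cite{WW,JR}. Since $\Gamma$ is continuous and $\Gamma(1.645)<2.064$, we obtain:

\begin{corollary}
\textsc{sirpfl} can be approximated within $\alpha_*$ in the uncapacitated variant, $\alpha_*+\eps$ in the splittable variant, and $2.064$ in the unsplittable variant. If all demands are at most $U/2$, the last ratio improves to $\Gamma(3/2)+\eps$.
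\end{corollary}

The next three subsections prove Theorem~\ref{thm:iap}. In them $\OPT$ refers to the \textsc{iap} instance, $1/\eps$ is a large integer, and the constants in $O(\cdot)$ are absolute.

\subsection{Blocks and groups}

The case of free trips is trivial, so we scale the trip cost and the capacity to $1$. We may assume that all demands are at most $1$. Indeed, in the splittable variant some optimal schedule delivers less than one unit of a given demand on each day before its due day; otherwise we could postpone a full trip. So from a demand of size at least $T+1$ we can remove full trips on its due day until less than $T+1$ remains. We cut the rest into pieces of size at most $1$.

Sort the demands by due day and call them \emph{items} $1,\dots,n$. Each trip can be postponed to the due day of its first item. We may therefore rename the days so that item $j$ is due on day $j$, repeating a day if necessary. Let $u_j\in(0,1]$ be the size of $j$, and let $c_j(s)$ be the holding cost of delivering all of it on day $s\le j$. The function $c_j$ is nonincreasing. By subtracting a cost common to all schedules, we assume $c_j(j)=0$. Note that $\OPT\ge\max\{1,\sum_ju_j\}$.

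From left to right, cut the days into maximal intervals $[b,b']$ with $\sum_{j=b}^{b'}(u_j+c_j(b))\le1$. We call them \emph{segments}. To \emph{reset} a segment means to take the items due in it off their trips and deliver them on one new trip on day $b$. This trip and its holding costs total at most $2$.

There are at most $3\OPT+1$ segments. To see this, let $b<b''$ be the first days of consecutive segments. Either the optimum has a trip in $(b,b'']$, or the sizes and optimal holding costs of the items in $[b,b'']$ sum to more than $1$. The claim follows because each item lies in at most two of these closed intervals.

Let $K=(6/\eps^7)^l$ for a \emph{level} $l\in\{1,\dots,1/\eps\}$, and put $L=6K/\eps$ and $G=L/\eps^6$. We combine runs of $K$ segments into \emph{blocks} and runs of $G$ segments into \emph{groups}; the last run may be shorter. The groups of level $l$ are then the blocks of level $l+1$. There are at most $3\eps\OPT$ boundaries between blocks and at most $3\OPT/G$ between groups. The items due in a block have total size at most $K$.

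An item is \emph{local} to the block in which it is due, and \emph{remote} for all blocks of earlier groups. We use the same words for the trips of these blocks.

\begin{lemma}\label{lem:struct}
In both capacitated variants there are a level and a schedule of cost $(1+O(\eps))\OPT$ such that:
\begin{enumerate}
\item[(a)] each block contains at most $L$ trips;
\item[(b)] each trip carries only local and remote items;
\item[(c)] the items due in any one block have holding cost at most $2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from an optimal schedule and scan the segments from left to right. If the current segment has more than $1/\eps$ trips, reset it and keep $1/\eps$ of the old trips. Postpone the other old trips to the first day of the next segment, or delete them if there is none. Each reset is charged to the trips that are kept, so resets cost at most $2\eps\OPT$. Now every segment has at most $1/\eps+1$ trips.

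We choose the level by the shifting technique~\cite{HM}. An item, or a part of it, is \emph{bad} for level $l$ if it is delivered in its own group but before its own block. It is bad for at most one level. So for some level the bad volume is at most $\eps\OPT$. Deliver each bad part on the first day of its own block instead, packing new trips by next-fit. This needs at most twice the moved volume plus one trip per block, and no trip in the first block. It costs $O(\eps)\OPT$ and establishes (b).

Finally, reset all segments of each block that violates (c). This does not increase the cost. Each block ends with at most $K(1/\eps+1)+(2K+1)+K\le L$ trips.
\qed\end{proof}

Our algorithms try all levels and return the cheapest result. From now on we fix the level given by Lemma~\ref{lem:struct}.

Remote items will be handled by a queue in each group. Volume is \emph{released} on some days of the group, and space is \emph{reserved} on some of its trips. Going through the days in order, we fill the reserved space with volume that has already been released. Let $W(s)$ and $R(s)$ be the volume released and the space reserved on days $\ge s$ of the group, where $s$ ranges up to the first day after the group. The volume left at the end is $\max_s[W(s)-R(s)]^+$.

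\begin{lemma}\label{lem:queue}
Suppose that for each $s$, both $W(s)$ and $R(s)$ are sums of independent random variables with values in $[0,L]$, and $\E W(s)\le\E R(s)\le\mu$. Then
\[ \E\max_s[W(s)-R(s)]^+\le2\eps\mu+4L/\eps^3 . \]
\end{lemma}

\begin{proof}
Split the range of $s$ into at most $1/\eps+1$ intervals, on each of which $\E R$ varies by at most $\eps\mu$. For $s$ in such an interval $[s',s'']$, monotonicity gives
\[ W(s)-R(s)\le\eps\mu+|W(s')-\E W(s')|+|R(s'')-\E R(s'')| . \]
All variances are at most $L\mu$. So the expected maximum is at most $\eps\mu+(4/\eps)\sqrt{L\mu}\le2\eps\mu+4L/\eps^3$.
\qed\end{proof}

\subsection{Splittable demands}

A \emph{configuration} $C$ of a block is a list of at most $L$ trips on days of that block. For fixed $\eps$ there are polynomially many. We regard trips of different configurations as distinct, and write $s_k$ for the day of trip $k$.

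Our linear program has a variable $y_C\ge0$ for each configuration. It also has a variable $x_{kj}\ge0$ for each trip $k$ and each item $j\ge s_k$ that is local or remote for $k$. It minimizes $\sum_C|C|y_C+\sum_{k,j}c_j(s_k)x_{kj}$ subject to
\begin{align}
&\sum_{C\text{ of }B}y_C=1\quad\text{for each block }B,&&\sum_{k\in C}x_{kj}\le y_C\quad\text{for all }C,j,\label{eq:lp1}\\
&\sum_kx_{kj}=1\quad\text{for each item }j,&&\sum_ju_jx_{kj}\le y_C\quad\text{for all }k\in C.\label{eq:lp2}
\end{align}
By Lemma~\ref{lem:struct}, its value is at most $(1+O(\eps))\OPT$.

Independently in each block, choose $C$ with probability $y_C$. For $k\in C$ write $\hat x_{kj}=x_{kj}/y_C$. Trip $k$ carries the fraction $\hat x_{kj}$ of each local item $j$, and reserves the space $\sum_{j\text{ remote}}u_j\hat x_{kj}$.

The remaining fraction of item $j$ is \emph{exported}. Its expectation is the sum of $x_{kj}$ over the trips $k$ for which $j$ is remote. Divide it among these trips, chosen or not, in proportion to $x_{kj}$, and release the share of $k$ on day $s_k$. Then run the queues, and deliver what is left in each queue on new trips on the first day of the next group.

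The schedule is feasible, because released items are due in later groups. The share of $k$ has expectation $x_{kj}$ and is delivered no earlier than $s_k$. So, apart from the new trips, the expected cost is at most the value of the program.

In each queue $\E W(s)=\E R(s)$, and each block contributes an independent amount of at most $L$ to either quantity. The expected reserved space in all groups together is at most $\OPT$, and the last group has no queue. By Lemma~\ref{lem:queue}, the expected number of new trips is at most
\[ 2\eps\OPT+\frac{3\OPT}G\Big(\frac{4L}{\eps^3}+1\Big)=O(\eps)\OPT . \]
Rescaling $\eps$ proves the first claim of Theorem~\ref{thm:iap}.

\subsection{Unsplittable demands}

Call item $j$ \emph{small} if $u_j\le\eps$, \emph{medium} if $\eps<u_j\le1/2$, and \emph{big} otherwise. Let $\bar u_j=u_j$ for small items. For the others, let $\bar u_j$ be $u_j$ rounded up to a multiple of $\eps^2/2$. The small items form one \emph{class}, and the others are divided into classes by $\bar u_j$. There are at most $3/\eps^2$ classes. Put $\eta=\eps/(2L)$, and let $b_j$ be the first day of the block of $j$.

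\smallskip\noindent\textbf{The program.}
A configuration now specifies:
\begin{itemize}
\item at most $L$ trips, in order of their days, each marked \emph{loose} or \emph{tight};
\item for each loose trip and each class of non-small items, a number of \emph{slots}, at most $1/\eps$;
\item for each tight trip, at most one big remote item that it \emph{claims}, with no item claimed twice;
\item at most $3K/\eta$ \emph{pinned} local items, each with a destination, which is a trip or ``export''.
\end{itemize}
There are still polynomially many configurations. Each small or medium item outside the first block gets a further variable $x_{0j}\ge0$, for delivery \emph{in bulk} on day $b_j$.

We keep~\eqref{eq:lp1} and replace~\eqref{eq:lp2} by $x_{0j}+\sum_kx_{kj}=1$ and the following conditions on $\hat x_{kj}=x_{kj}/y_C$. They become linear when multiplied by $y_C$. The exported fraction of a local item $j$ is $1-\sum_{k\in C}\hat x_{kj}$.
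\begin{enumerate}
\item Pinned items go entirely to their destinations. Any other local item $j$ may use trip $k$ only if $u_j+c_j(s_k)\le\eta$, and may be exported only if $u_j+c_j(b_j)\le\eta$.
\item A tight trip carries all of its claimed item, no other remote item, and a total load of at most $1$.
\item On a loose trip, the fractions of the remote items of each non-small class sum to the number of slots. The load, with remote items counted at size $\bar u_j$, is at most $1-\eps/2$.
\end{enumerate}
The objective charges $1$ for a loose trip and $3/2$ for a tight one. Variable $x_{kj}$ has cost $c_j(s_k)$. Variable $x_{0j}$ has cost $c_j(b_j)+1/2$ if $j$ is medium, and $c_j(b_j)+2u_j$ if $j$ is small.

\begin{lemma}\label{lem:lp}
The value of this program is at most $(3/2+O(\eps))\OPT$.
\end{lemma}

\begin{proof}
Modify each trip of the schedule of Lemma~\ref{lem:struct} as follows.
\begin{itemize}
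\item If it has a remote medium item, move one such item to bulk and mark the trip loose.
\item Otherwise, if its remote small items have volume at least $\eps$, move some of them, of total volume in $[\eps,2\eps]$, to bulk and mark the trip loose.
\item Otherwise move all its remote small items to bulk and mark it tight. At most one remote item remains. That item is big, and the trip claims it.
\end{itemize}
In each case the trip and its bulk items are charged at most $3/2+2\eps$, and no holding cost increases. A loose trip has load at most $1-\eps$. It has fewer than $1/\eps$ non-small items, so rounding their sizes adds at most $\eps/2$.

Pin the items whose size plus holding cost exceeds $\eta$. By (c), at most $3K/\eta$ of them are due in any block. The remaining items satisfy Condition~1, since an exported item has holding cost at least $c_j(b_j)$.
\qed\end{proof}

\noindent\textbf{The rounding.}
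Choose a configuration in each block as before. The random choices below are made independently for different blocks.

\emph{Making room.} In each block choose the odd or the even trips, each with probability $1/2$. Every tight trip of this parity drops its claim if it has one. If it has none, we add an empty trip on the same day. Of any two consecutive trips, one now has spare space $\eps/2$ on its day, either in itself or in the added trip.

\emph{Local items.} Consider the bipartite graph of fractional assignments between the unpinned local items and the destinations (the trips and ``export''). While it contains a cycle, shift volume around the cycle until some assignment becomes integral. Choose the direction at random so that expectations are preserved, as in~\cite{GKPS}. Loads do not change, and we end with a forest. An item with a fractional edge has at least two such edges, and there are at most $L+1$ destinations. So at most $L$ items remain fractional. All other items follow their integral assignments.

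Let $j$ be a fractional item. If it is partly exported, put it on a new trip on day $b_j$; one such trip per block suffices, and the first block exports nothing. Otherwise $j$ uses two trips $k<k'$. Put it in the spare space belonging to trip $k$ or $k+1$, whose day lies between $s_k$ and $s_{k'}\le j$. By Condition~1, the fractional items of a block have total size and total holding cost at most $L\eta=\eps/2$. So they fit, and their cost over all blocks is $O(\eps)\OPT$.

\emph{Exported items.} Item $j$ is exported with probability at most $x_{0j}+\sum_kx_{kj}$, where $k$ ranges over the trips for which $j$ is remote. If so, it picks bulk or one of these trips, chosen or not, with probability proportional to the corresponding variable.
\begin{itemize}
\item If it picks bulk, it is delivered on day $b_j$. We pack medium items two per trip and small items by next-fit. The objective pays for this, up to two trips in each block other than the first.
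\item If it picks a loose trip $k$, we release the volume $\bar u_j$ on day $s_k$, in a separate queue for its class. A chosen loose trip reserves $\sum_j\bar u_j\hat x_{kj}$ in that queue, summed over the remote items of the class.
\item If it picks a tight trip, we put it on any chosen trip that still claims it. If there is none, it travels alone on day $j$.
\end{itemize}
What is left in the queues is packed by next-fit on the first day of the next group.

\smallskip\noindent\textbf{The cost.}
The queues satisfy the assumptions of Lemma~\ref{lem:queue}, since $\bar u_j\le2u_j$ and $2K\le L$. In a non-small class the reserved space consists of whole slots, so items need not be split. In the small class, keeping items whole wastes less than $\eps$ on each trip. The expected volume left in all queues is therefore at most
\[ O(\eps)\OPT+\frac{3\OPT}G\cdot\frac3{\eps^2}\cdot\frac{4L}{\eps^3}=O(\eps)\OPT . \]

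Item $j$ is put on a claiming trip $k$ with probability at most $x_{kj}$, and travelling alone has no holding cost. Together with the preceding bounds, this shows that the objective pays for all holding costs, up to $O(\eps)\OPT$. The charge $3/2$ for a tight trip without a claim pays for the trip added with probability $1/2$.

It remains to pay for big items that travel alone. Let $q_j$ be the sum of $x_{kj}$ over the trips that claim $j$. The extra charge of $1/2$ for each of these trips gives $j$ a budget of $q_j/2$. Item $j$ picks a tight trip with probability at most $q_j$. Independently of this, and of one another, the blocks of earlier groups keep a claim on $j$ with probabilities that sum to $q_j/2$. So $j$ travels alone with probability at most $q_je^{-q_j/2}$. The function $qe^{-q/2}$ is concave on $[0,1]$, and its tangent at $q=0.63$ shows that $qe^{-q/2}\le q/2+0.1449$.

By Lemma~\ref{lem:lp}, the expected cost is at most
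\[ (3/2+O(\eps))\OPT+0.1449\cdot(\text{number of big items}). \]
There are at most $\OPT$ big items, and none if all demands are at most $U/2$. This completes the proof of Theorem~\ref{thm:iap}.\qed

\subsection{A lower bound for unsplittable demands}\label{sec:hard}

We combine the reduction of Guha and Khuller~\cite{GK} with the hardness of Partition, which was used for \textsc{iap} in~\cite{JR}. We need the following theorem of Dinur and Steurer~\cite{DS}. For every $\eps>0$, it is NP-hard to distinguish set cover instances with $n$ elements that have a cover of size $k$ from those with no cover of size at most $(1-\eps)k\ln n$.

\begin{theorem}
Unless $\mathrm P=\mathrm{NP}$, no polynomial algorithm for unsplittable \textsc{sirpfl} has a constant ratio below $\Gamma(3/2)$. This holds even if all holding costs are zero and all demands are at most $U/2$.
\end{theorem}

\begin{proof}
Let $\beta=\Gamma(3/2)$, and suppose that the ratio $\beta-\sigma$ is attained for some $\sigma>0$. Put $\lambda=6e^{-\beta}$. The convex function $t\mapsto\lambda t+3+6e^{-t}$ is minimized at $t=\beta$, so
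\begin{equation}\label{eq:tan}
\lambda t+3+6e^{-t}\ge\beta(\lambda+2)\qquad\text{for all }t\ge0 .
\end{equation}
Replacing $\lambda$ by a close rational number only affects the value of $\sigma$ below.

Reduce a given formula both to the set cover problem above, with a small $\eps$ to be fixed later, and to Partition. If the Partition numbers sum to $B$, add four numbers equal to $B$ and set $U=5B/2$. Each number is now at most $U/2$. The numbers fit into two trips exactly when the formula is satisfiable, and they never fit into one.

We cover the elements in rounds. In each round the $n'$ uncovered elements are the clients, and each has these numbers as its demands. The sets are facilities of cost $\lambda n'/k$. A set is at distance $1$ from its elements and at distance $3$ from the other elements. All remaining distances are $2$. We run the algorithm and add the opened sets to the cover.

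We accept if some client is served by two trips, or if we complete a cover of size at most $(1-\eps)k\ln n$. We reject if a larger cover is completed or a round covers nothing. An unsatisfiable formula is never accepted.

Suppose the formula is satisfiable but no client is ever served by two trips. In each round the optimum is at most $(\lambda+2)n'$. If the algorithm opens $tk$ sets and leaves a fraction $\nu$ of the clients uncovered, it pays at least $(\lambda t+3(1+2\nu))n'$. Hence $t\le t_0:=\beta(\lambda+2)/\lambda$, and~\eqref{eq:tan} gives
\[ \nu\le e^{-t}-\sigma/3\le e^{-(1+\sigma')t},\qquad\text{where }\sigma'=\sigma/(3t_0). \]
So the cover has at most $k\big(\ln n/(1+\sigma')+t_0\big)$ sets. For $\eps=\sigma'/(2+2\sigma')$ and large $n$, we accept. Instances with bounded $n$ can be solved directly. Thus we decide satisfiability in polynomial time.
\qed\end{proof}

By repeating each round, the same proof excludes randomized algorithms unless $\mathrm{NP}=\mathrm{RP}$.

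\end{document}
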